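# Vinberg's Problem for Arbitrary Shifts of Argument

Claude

*Autonomous unpublished manuscript*

**Abstract:** Let $\mathfrak g$ be a complex semisimple Lie algebra. We prove that for every $\mu\in\mathfrak g$, regular or not, the Mishchenko–Fomenko subalgebra of $\mathrm S(\mathfrak g)$ is the graded image of a commutative subalgebra of $\mathrm U(\mathfrak g)$. This completes the solution of Vinberg's problem. In fact the whole algebraic closure of the Mishchenko–Fomenko subalgebra lifts isomorphically onto a maximal commutative subalgebra of $\mathrm U(\mathfrak g)^{\mathfrak g_\mu}$. The proof is the same for all types. It also quantizes the Poisson commutative subalgebras attached to arbitrary symmetric pairs.

## Introduction

This article is about commutative subalgebras in the enveloping algebra of a complex semisimple Lie algebra $\mathfrak g$. Fix $\mu\in\mathfrak g$. The functions $x\mapsto P(x+t\mu)$, where $P$ is an invariant polynomial and $t\in\mathbb C$, generate a Poisson commutative subalgebra $F_\mu$ of $\mathrm S(\mathfrak g)$; see [MF]. Vinberg's problem [V] asks for a commutative subalgebra of $\mathrm U(\mathfrak g)$ whose graded image is exactly $F_\mu$.

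For classical $\mathfrak g$ and regular semisimple $\mu$, Nazarov and Olshanski [NO] obtained such subalgebras from Bethe subalgebras of Yangians and twisted Yangians. Tarasov [Ta] gave another construction in type $A$. Rybnikov [R] and Feigin, Frenkel and Toledano Laredo [FFT] used the centre of the affine algebra at the critical level. For all $\mathfrak g$ and $\mu$ this gives a commutative subalgebra $\mathcal A_\mu$ with $\operatorname{gr}\mathcal A_\mu\supset F_\mu$, and equality holds when $\mu$ is regular. For singular $\mu$ the problem was solved in type $A$ by Futorny and Molev [FM]. Molev and Yakimova [MY] solved it in type $C$, and in other types under additional conditions on $\mu$.

These solutions concern cases where $F_\mu$ is a polynomial algebra, so that it is enough to lift free generators to commuting elements. In general the shifts of invariants satisfy non-linear relations, which depend on the orbit of $\mu$, and the relations have to be lifted too. For the closely related Hitchin maps such relations have been studied in the orthogonal case [BK, WWW].

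Our main result is Theorem 3.2, which solves Vinberg's problem for all $\mathfrak g$ and all $\mu$. Let $B_\mu$ be the algebraic closure of $F_\mu$ in $\mathrm S(\mathfrak g)$. We construct an algebra homomorphism $\varphi:B_\mu\to\mathrm U(\mathfrak g)$ such that every homogeneous $b$ is the symbol of $\varphi(b)$. Then $\operatorname{gr}\varphi(F_\mu)=F_\mu$. The image of $\varphi$ is maximal commutative in $\mathrm U(\mathfrak g)^{\mathfrak g_\mu}$, which extends [NO, Theorem 4.6] to arbitrary shifts. Theorem 3.4 is the analogous result for the subalgebras that Panyushev and Yakimova [PY] attach to involutions of $\mathfrak g$.

We never compute the relations. In Section 1 we state a lifting theorem valid for any Lie algebra, and in Section 2 we prove it. Its main hypothesis is that the null cone of the given subalgebra has the expected dimension. The spectrum of the algebraic closure is then a finite image of a vector space, and this forces the quantum deformation of the spectrum to be trivial. The depth argument used here goes back to Schlessinger [S]. The applications are stated in Section 3, and their hypotheses are checked in Section 4. There we use the linear algebra of Bolsinov [Bol], and adapt the proof that the global nilpotent cone is isotropic [Gi, BKV]. For regular $\mu$ the dimension of the null cone was found by Moreau [M].

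It was conjectured in [FFT] that the particular algebra $\mathcal A_\mu$ always solves Vinberg's problem. We do not decide this conjecture. Our solution $\varphi(F_\mu)$ and the algebra $\mathcal A_\mu$ lie in the same commutative algebra $\varphi(B_\mu)$, which is a finite module over each of them.

## 1. Lifts of Poisson commutative subalgebras

Let $\mathfrak q$ be a finite-dimensional complex Lie algebra. We regard $\mathrm S(\mathfrak q)$ as the algebra of polynomial functions on $\mathfrak q^*$, so that the differential $d_xa$ of a function $a$ at a point $x$ lies in $\mathfrak q$. The Poisson bracket is
$$
\{a,b\}(x)=\alpha_x(d_xa,d_xb),\qquad \alpha_x(\xi,\eta)=x([\xi,\eta]).
$$
For a subspace $\mathcal A\subset\mathrm U(\mathfrak q)$ denote by $\operatorname{gr}\mathcal A\subset\mathrm S(\mathfrak q)$ the span of the principal symbols of its elements.

A *lift* of a graded subalgebra $B\subset\mathrm S(\mathfrak q)$ is an algebra homomorphism $\varphi:B\to\mathrm U(\mathfrak q)$ such that every non-zero homogeneous $b\in B$ is the principal symbol of $\varphi(b)$. If $\varphi$ is a lift, then for each graded subalgebra $F\subset B$ the algebra $\varphi(F)$ is commutative and $\operatorname{gr}\varphi(F)=F$.

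Fix a Lie subalgebra $\mathfrak k\subset\mathfrak q$ and a finitely generated graded Poisson commutative subalgebra $F\subset\mathrm S(\mathfrak q)^{\mathfrak k}$. Let $N$ be the transcendence degree of $F$, and put
$$
L_x=\{\,d_xa\mid a\in F\,\}\subset\mathfrak q .
$$
The *null cone* of $F$ is the common zero set of its homogeneous elements of positive degree. We call the pair $(F,\mathfrak k)$ *admissible* if the following three conditions hold.

**(A1)** The null cone of $F$ has codimension $N$ in $\mathfrak q^*$.

**(A2)** There is a non-zero $h\in\mathrm S(\mathfrak k)$ such that, outside a closed subset of codimension at least 2 in $\mathfrak q^*$, the condition $h(x)\ne0$ implies $\dim L_x=N$.

**(A3)** For generic $x$ the orthogonal complement of $L_x+\mathfrak k$ with respect to $\alpha_x$ is $L_x$.

Denote by $B$ the algebra of all elements of $\mathrm S(\mathfrak q)$ which are algebraic over $F$.

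**Lemma 1.1.** *Assume (A3). If a regular function $w$ on an irreducible variety étale over $\mathfrak q^*$ Poisson commutes with $F$ and $\mathfrak k$, then $w$ is algebraic over $F$. The algebra $B$ is the Poisson centralizer of $F$ in $\mathrm S(\mathfrak q)^{\mathfrak k}$. In particular, $B$ is graded.*

*Proof.* By (A3) the differential of $w$ at a generic point lies in $L_x$, which gives the first statement. Conversely, the Poisson bracket with an element of $F$ or $\mathfrak k$ is a derivation vanishing on $F$, hence on $B$. $\square$

**Theorem 1.2.** *Let the pair $(F,\mathfrak k)$ be admissible. Let $\mathcal A\subset\mathrm U(\mathfrak q)^{\mathfrak k}$ be a commutative subalgebra with $\operatorname{gr}\mathcal A\supset F$, and let $\mathcal B$ be the centralizer of $\mathcal A$ in $\mathrm U(\mathfrak q)^{\mathfrak k}$. Then $B$ is a finite $F$-module, and $B$ has a lift whose image is $\mathcal B$.*

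Section 2 is devoted to the proof. The theorem implies that $\mathcal B$ is commutative. Since $\mathcal B$ contains $\mathcal A$, it is then maximal commutative in $\mathrm U(\mathfrak q)^{\mathfrak k}$. It is also a finite $\mathcal A$-module, because $\operatorname{gr}\mathcal B=B$ is finite over $\operatorname{gr}\mathcal A$.

## 2. Proof of Theorem 1.2

Write $R=\mathrm S(\mathfrak q)$ and $X=\operatorname{Spec}B$, and let $f:\mathfrak q^*\to X$ be the natural map. The first three lemmas concern the geometry of $X$.

**Lemma 2.1.** (i) *For some linear subspace $V\subset\mathfrak q^*$ of dimension $N$ the restriction $\nu:V\to X$ of $f$ is finite and surjective. The algebra $B$ is finite over $F$.*

(ii) *The preimage under $f$ of a closed subset of codimension $k$ has codimension at least $k$.*

(iii) *There is a $B$-linear map $\pi:R\to B$ identical on $B$.*

(iv) *The algebra $B$ is factorial.*

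*Proof.* By (A1) we can choose $V$ meeting the null cone only at $0$. By the graded Nakayama lemma $\mathbb C[V]$ is a finite $F$-module. Hence some $a_1,\dots,a_N\in F$ have algebraically independent restrictions to $V$. They form a transcendence basis of $B$. Any non-zero $b\in B$ divides the non-zero constant term of its minimal equation over $\mathbb C[a_1,\dots,a_N]$, so $b|_V\ne0$. Thus $F\subset B\subset\mathbb C[V]$, which gives (i).

The points where the fibre of $f$ has local dimension greater than $\dim\mathfrak q-N$ form a closed cone. By (A1) this cone does not contain $0$, so it is empty. This gives (ii).

The algebra $B$ is normal, being algebraically closed in the normal domain $R$. Let $\delta$ be the degree of $\nu$. For (iii), restrict to $V$, take the trace $\mathbb C[V]\to B$ and divide by $\delta$.

Let $D$ be a prime divisor of $X$. The preimages of the singular locus of $X$ in $V$ and in $\mathfrak q^*$ have codimension at least 2. So $D$ can be pulled back to both spaces, and $\nu^*D=\operatorname{div}v$, $f^*D=\operatorname{div}w$ for some $v\in\mathbb C[V]$ and $w\in R$. The norm $b\in B$ of $v$ has the divisor $\delta D$. Hence $b$ is a constant multiple of $w^\delta$. Therefore $w\in B$, and $D$ is the divisor of $w$ on $X$. $\square$

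Denote by $T$ the sheaf of derivations of $\mathcal O_X$. It is reflexive.

**Lemma 2.2.** *The singular locus of $X$ contains a closed subset $\Sigma$, of codimension at least 3 in $X$, with the following properties.*

(i) *Every point of $X\setminus\Sigma$ has an étale neighbourhood which is also étale over $\mathbb C^N/\Gamma$, for some finite linear group $\Gamma$ without reflections.*

(ii) $H^1(X\setminus\Sigma,T)=0$.

*Proof.* A direct summand of a polynomial ring has rational singularities [Bou]. By Lemma 2.1 this applies to $B$, and the canonical sheaf of $X$ is trivial. So $X$ has canonical singularities. Such a variety has only quotient singularities outside a closed subset $\Sigma$ of codimension at least 3; see [GKKP, Proposition 9.3]. By Artin approximation [A] the analytic charts can be replaced by étale ones. This is (i).

For a finite surjective map of smooth varieties, the trace of a regular differential form is regular. Apply this to $\nu$ over the smooth locus of $X$. We find that the sheaf of reflexive $(N-1)$-forms on $X$ is a direct summand of $\nu_*\Omega_V^{N-1}$. This sheaf is isomorphic to $T$, since the canonical sheaf is trivial. So $H^1(X\setminus\Sigma,T)$ is a direct summand of $H^1(V\setminus\nu^{-1}\Sigma,\Omega_V^{N-1})$. The latter group vanishes because $\nu^{-1}\Sigma$ has codimension at least 3 in $V$. $\square$

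Let $X^\circ$ be the open set of those smooth points of $X$ where the cotangent space is spanned by the differentials of elements of $F$ and of $B\cap\mathrm S(\mathfrak k)$.

**Lemma 2.3.** *The complement of $X^\circ$ has codimension at least 2 in $X$.*

*Proof.* We show that $X^\circ$ meets every prime divisor $D$. By Lemma 2.1 we have $D=\operatorname{div}b$ for some $b\in B$.

Suppose that some irreducible factor of $b$ in $R$ does not divide the polynomial $h$ from (A2). Take a generic zero $x$ of this factor. Then $\dim L_x=N$, and by Lemma 2.1(ii) the point $f(x)\in D$ is smooth in $X$. Hence $f(x)\in X^\circ$.

Otherwise all irreducible factors of $b$ divide $h$, so $b\in\mathrm S(\mathfrak k)$. Since $D$ is finite over $\operatorname{Spec}F$, the differentials of elements of $F$ span the cotangent space of $D$ at a generic point. Together with $db$ they span the cotangent space of $X$ there. $\square$

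Now consider the $\mathbb C[\hbar]$-algebra generated by $\mathfrak q$ with the relations $\xi\eta-\eta\xi=\hbar[\xi,\eta]$. Symmetrization identifies it with the space $R[\hbar]$, equipped with a product
$$
a*b=ab+\hbar\,C_1(a,b)+\hbar^2C_2(a,b)+\cdots .
\tag{2.1}
$$
The $C_k$ are bidifferential operators with polynomial coefficients [Gu], and $a*b-b*a=\hbar\{a,b\}+O(\hbar^2)$. The product is homogeneous if we set $\deg\hbar=1$. At $\hbar=1$ we recover $\mathrm U(\mathfrak q)$.

For $u\in\mathrm U(\mathfrak q)$ of degree $m$, let $\hat u\in R[\hbar]$ be the homogeneous element of degree $m$ which specializes to $u$. Its constant term is the symbol of $u$. If $u$ and $u'$ commute, so do $\hat u$ and $\hat u'$.

If $Y$ is étale over $X$, then $\mathfrak q^*_Y=\mathfrak q^*\times_XY$ is étale over $\mathfrak q^*$. Differential operators extend uniquely along étale maps. So (2.1) defines a sheaf of associative algebras
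$$
\mathcal U(Y)=\mathcal O(\mathfrak q_Y^*)[[\hbar]]
$$
on the étale site of $X$. Let $\mathcal C\subset\mathcal U$ be the subsheaf of sections commuting with $\hat u$ for all $u$ in $\mathcal A$ and in $\mathfrak k$. The map $\pi$ extends to $\mathcal O(Y)$-linear maps $\mathcal O(\mathfrak q_Y^*)\to\mathcal O(Y)$, which we apply to power series coefficientwise.

**Lemma 2.4.** *On the étale site of $X^\circ$ the sheaf $\mathcal C$ is commutative, and taking the constant term identifies $\mathcal C/\hbar\,\mathcal C$ with $\mathcal O$. The map $\pi:\mathcal C\to\mathcal O[[\hbar]]$ is an isomorphism of sheaves of $\mathbb C[[\hbar]]$-modules.*

*Proof.* The statements are local. So let $Y$ be connected, affine and étale over $X^\circ$. We may assume that some homogeneous $a_1,\dots,a_N$, each lying in $F$ or in $B\cap\mathrm S(\mathfrak k)$, define an étale map $Y\to\mathbb C^N$.

We first show that the lowest non-zero coefficient $w$ of a section of $\mathcal C(Y)$ lies in $\mathcal O(Y)$. The field $\mathbb C(X)$ is algebraically closed in $\mathbb C(\mathfrak q^*)$. Indeed, after multiplication by a suitable non-zero element of $B$, an algebraic element becomes integral over $B$, so it lies in $R$ and hence in $B$. It follows that $\mathbb C(Y)\otimes_{\mathbb C(X)}\mathbb C(\mathfrak q^*)$ is a field in which $\mathbb C(Y)$ is algebraically closed. This field contains $\mathcal O(\mathfrak q_Y^*)$. The function $w$ Poisson commutes with $F$ and $\mathfrak k$. By Lemma 1.1 we get $w=a/a'$ with $a,a'\in\mathcal O(Y)$. Then $a'\pi(w)=a$, so $w=\pi(w)\in\mathcal O(Y)$.

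Next we lift the coordinates. If $a_i\in F$, choose $u_i\in\mathcal A$ with the symbol $a_i$. Otherwise $a_i\in\mathrm S(\mathfrak k)^{\mathfrak k}$ by Lemma 1.1, and we take for $u_i$ its symmetrization, which is central in $\mathrm U(\mathfrak k)$. The elements $u_i$ commute with each other, with $\mathcal A$ and with $\mathfrak k$.

We claim that there is a homomorphism $\psi:\mathcal O(Y)\to\mathcal U(Y)$ with $\psi(a_i)=\hat u_i$ and $\psi(a)\equiv a$ modulo $\hbar$. Suppose it has been defined modulo $\hbar^n$, where $n\geqslant1$. Let $E$ be the preimage of $\psi(\mathcal O(Y))$ in $\mathcal U(Y)/\hbar^{n+1}$. It is an extension of $\mathcal O(Y)$ by the central square-zero ideal $\hbar^n\mathcal O(\mathfrak q_Y^*)$. The commutator in $E$ gives a biderivation of $\mathcal O(Y)$ with values in this ideal. The biderivation vanishes on all pairs $(a_i,a_j)$, hence it is zero. So $E$ is commutative. Since $\mathcal O(Y)$ is étale over $\mathbb C[a_1,\dots,a_N]$, the assignment $a_i\mapsto\hat u_i$ extends uniquely to a splitting $\mathcal O(Y)\to E$. This proves the claim.

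Let $u$ lie in $\mathcal A$ or in $\mathfrak k$. If the map $a\mapsto[\hat u,\psi(a)]$ were non-zero, its lowest term in $\hbar$ would be a non-zero derivation $\mathcal O(Y)\to\mathcal O(\mathfrak q_Y^*)$ vanishing on all $a_i$. This is impossible, so $\psi$ takes values in $\mathcal C(Y)$.

By the first step we can now remove the coefficients of any section of $\mathcal C(Y)$ one at a time, subtracting elements $\hbar^n\psi(w)$. Thus $\psi$ extends to an algebra isomorphism $\mathcal O(Y)[[\hbar]]\to\mathcal C(Y)$. The composition $\pi\circ\psi$ is the identity modulo $\hbar$, so it is bijective. $\square$

Put $\mathcal C_n=\mathcal C/\hbar^n\mathcal C$. The isomorphism $\pi$ need not be multiplicative, but it is defined globally. Therefore
$$
\mathcal C_{n+1}(Y)\to\mathcal C_n(Y)\ \text{ is surjective for every $Y$ étale over }X^\circ,
\tag{2.2}
$$
whether $Y$ is affine or not. This is what makes the next lemma work.

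**Lemma 2.5.** *Let $n\geqslant1$, and let $\varphi_n:B\to\mathcal C_n(X^\circ)$ be an algebra homomorphism which is the identity modulo $\hbar$. Then $\varphi_n$ lifts to a homomorphism $B\to\mathcal C_{n+1}(X^\circ)$.*

*Proof.* Each $\mathcal C_n$ is a commutative nilpotent thickening of $\mathcal O$. So $\varphi_n$ extends uniquely to a homomorphism $\mathcal O\to\mathcal C_n$ of étale sheaves on $X^\circ$. Since $X^\circ$ is smooth, this homomorphism lifts to $\mathcal C_{n+1}$ over every affine open subset. Two local lifts differ by $\hbar^n$ times a vector field. The differences define a class $\theta\in H^1(X^\circ,T)$, and we have to prove that $\theta=0$.

Let $Y$ be étale over $X^\circ$ and let $z\in\mathcal O(Y)$. The class $\theta(z)\in H^1(Y,\mathcal O)$ is represented by the differences of local lifts of the section $\varphi_n(z)\in\mathcal C_n(Y)$. By (2.2) this section has a global lift. Hence
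$$
\theta(z)=0 .
\tag{2.3}
$$

Take an étale neighbourhood $X'$ as in Lemma 2.2(i), and put $W=X'\times_{\mathbb C^N/\Gamma}\mathbb C^N$. Then $W/\Gamma=X'$, and the coordinates $z_1,\dots,z_N$ of $\mathbb C^N$ are étale coordinates on $W$. Let $Y\subset W$ be the preimage of $X^\circ$. As $\Gamma$ has no reflections, it acts freely over the smooth locus of $X'$, so $Y$ is étale over $X^\circ$. The pull-back of $\theta$ to $Y$ is
$$
\theta(z_1)\,\partial/\partial z_1+\dots+\theta(z_N)\,\partial/\partial z_N ,
$$
which is zero by (2.3). Averaging over $\Gamma$, we see that $\theta$ vanishes on $Y/\Gamma$, the preimage of $X^\circ$ in $X'$.

Let $j$ be the embedding of $X^\circ$ into $X\setminus\Sigma$. By Lemma 2.3 we have $j_*T=T$. The Leray spectral sequence gives an exact sequence
$$
H^1(X\setminus\Sigma,T)\to H^1(X^\circ,T)\to H^0(X\setminus\Sigma,\mathrm R^1j_*T).
$$
We have just shown that the image of $\theta$ in the last group is zero étale locally, hence zero. The first group vanishes by Lemma 2.2(ii). So $\theta=0$. $\square$

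We can now finish the proof of Theorem 1.2. By Lemmas 2.1 and 2.3 the complement of $f^{-1}(X^\circ)$ has codimension at least 2. So $\mathcal C(X^\circ)$ is the centralizer in $R[[\hbar]]$ of a family of homogeneous elements. Hence $\mathcal C_n(X^\circ)=\mathcal C(X^\circ)/\hbar^n$ is a graded subalgebra of $R[\hbar]/\hbar^n$, and $\mathcal C_1(X^\circ)=B$.

Suppose that $\varphi_n$ preserves degrees, and let $\varphi'$ be a lift given by Lemma 2.5. For $b$ of degree $m$ write $\varphi'(b)=\varphi_{n+1}(b)+\varepsilon(b)$, where $\varphi_{n+1}(b)$ is the component of degree $m$. Then $\varepsilon(b)\in\hbar^nB$. For $b'$ of degree $m'$ we have
$$
\varphi'(bb')=\varphi_{n+1}(b)*\varphi_{n+1}(b')+\varepsilon(b)\,b'+b\,\varepsilon(b').
$$
The last two terms have no component of degree $m+m'$. So $\varphi_{n+1}$ is a homomorphism which lifts $\varphi_n$ and preserves degrees.

Starting from the identity map $\varphi_1$ we obtain in the limit a homomorphism $B\to\mathcal C(X^\circ)$ preserving degrees. Its values are therefore polynomials in $\hbar$. Setting $\hbar=1$ we get a lift $\varphi:B\to\mathrm U(\mathfrak q)$ with values in $\mathcal B$. By Lemma 1.1 the symbol of any element of $\mathcal B$ lies in $B$. Induction on the degree then gives $\varphi(B)=\mathcal B$. Theorem 1.2 is proved.

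## 3. Shift of argument subalgebras and symmetric pairs

From now on $\mathfrak g$ is semisimple of rank $r$, with the adjoint group $G$. We identify $\mathfrak g^*$ with $\mathfrak g$ by the Killing form $(\,,\,)$. Let $P_1,\dots,P_r$ be free homogeneous generators of $\mathrm S(\mathfrak g)^{\mathfrak g}$, of degrees $d_1,\dots,d_r$, and put $\chi=(P_1,\dots,P_r)$.

We will use some standard facts; see [K]. Each fibre of $\chi$ is a finite union of orbits. Every orbit has dimension at most $\dim\mathfrak g-r$. The non-regular elements form a closed subset of codimension 3. If $x$ is regular, then $d_xP_1,\dots,d_xP_r$ form a basis of its centralizer $\mathfrak g_x$, which is the kernel of $\alpha_x$.

We will also use the theorem of Feigin and Frenkel [FF, F]. Let $\hat{\mathfrak g}$ be the central extension of $\mathfrak g((t))$, taken at the critical level. Identify its vacuum module with $\mathrm U(t^{-1}\mathfrak g[t^{-1}])$. The $\mathfrak g[[t]]$-invariants in this module form a commutative subalgebra $\mathfrak z$. For each $i$ it contains an element $S_i$, of degree $-d_i$ in $t$, whose symbol is $P_i$ written in the variables $\xi t^{-1}$.

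For $\mu\in\mathfrak g$ let $F_\mu\subset\mathrm S(\mathfrak g)$ be the subalgebra generated by the coefficients of the polynomials $P_i(\mu+zx)$ in $z$. Equivalently, it is generated by the functions $P_i(x+t\mu)$ with $t\in\mathbb C$. The next proposition is taken from [R] and [FFT, Proposition 3.12]. We recall its short proof.

**Proposition 3.1.** *There is a commutative subalgebra $\mathcal A_\mu\subset\mathrm U(\mathfrak g)^{\mathfrak g_\mu}$ such that $\operatorname{gr}\mathcal A_\mu\supset F_\mu$.*

*Proof.* The assignment $\xi t^{-k}\mapsto z^k\xi+\delta_{k1}(\mu,\xi)$ defines a $\mathfrak g_\mu$-equivariant homomorphism $\mathrm U(t^{-1}\mathfrak g[t^{-1}])\to\mathrm U(\mathfrak g)[z]$. Let $\mathcal A_\mu$ be generated by the coefficients of the images of the elements of $\mathfrak z$. The coefficient at $z^k$ in the image of $S_i$ has degree at most $k$. Its class in $\mathrm S^k(\mathfrak g)$ is the coefficient at $z^k$ in $P_i(\mu+zx)$. $\square$

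Let $B_\mu$ be the algebraic closure of $F_\mu$ in $\mathrm S(\mathfrak g)$. Let $\mathcal B_\mu$ be the centralizer of $\mathcal A_\mu$ in $\mathrm U(\mathfrak g)^{\mathfrak g_\mu}$.

**Theorem 3.2.** *For every $\mu\in\mathfrak g$ the algebra $B_\mu$ has a lift $\varphi$ with the image $\mathcal B_\mu$. In particular, $\varphi(F_\mu)$ is a commutative subalgebra of $\mathrm U(\mathfrak g)$ and*
$$
\operatorname{gr}\varphi(F_\mu)=F_\mu .
$$
*The algebra $\mathcal B_\mu$ is maximal commutative in $\mathrm U(\mathfrak g)^{\mathfrak g_\mu}$. It is a finite module over $\mathcal A_\mu$ and over $\varphi(F_\mu)$.*

There is a twisted counterpart of this theorem. Let $\sigma$ be an involutive automorphism of $\mathfrak g$. Let $\mathfrak g_0$ and $\mathfrak g_1$ be its eigenspaces for the eigenvalues $1$ and $-1$, and write $x=x_0+x_1$ accordingly. Following [PY], consider the subalgebra $F_\sigma\subset\mathrm S(\mathfrak g)$ generated by the coefficients of the polynomials $P_i(x_0+zx_1)$ in $z$. The construction below is the one-point case of the cyclotomic Gaudin model of Vicedo and Young [VY].

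**Proposition 3.3.** *There is a commutative subalgebra $\mathcal A_\sigma\subset\mathrm U(\mathfrak g)^{\mathfrak g_0}$ such that $\operatorname{gr}\mathcal A_\sigma\supset F_\sigma$.*

*Proof.* Let $M$ be the $\hat{\mathfrak g}$-module of critical level induced from the trivial representation of $t\mathfrak g[[t]]$. It carries a commuting right action of $\mathrm U(\mathfrak g)$. Its associated graded space consists of the polynomial functions of $\gamma(t)\in t^{-1}\mathfrak g[[t]]$. The Fourier coefficients of the vertex operators of $S_1,\dots,S_r$ are central in the completed enveloping algebra [F]. Applied to the generator of $M$, they give vectors whose symbols in degree $d_i$ are the coefficients of $P_i(\gamma(t))$.

Let $\mathfrak m$ be the Lie algebra of rational functions $\xi(u)$ with values in $\mathfrak g$ which have poles only at $\pm1$, vanish at $\infty$ and satisfy $\xi(-u)=\sigma\xi(u)$. Expansion in $t=u-1$ makes $\mathfrak m$ a complement to $\mathfrak g[[t]]$ in $\mathfrak g((t))$. For $\xi,\eta\in\mathfrak m$ the residues of $(d\xi,\eta)$ at $1$ and $-1$ are equal and add up to zero. So $\mathfrak m$ is a subalgebra of $\hat{\mathfrak g}$, and $M/\mathfrak mM=\mathrm U(\mathfrak g)$.

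The central elements act on this quotient by commuting operators. These operators also commute with the right action of $\mathrm U(\mathfrak g)$ and with the left action of $\mathfrak g_0$. Hence they are left multiplications by commuting elements of $\mathrm U(\mathfrak g)^{\mathfrak g_0}$. Let $\mathcal A_\sigma$ be generated by these elements.

On symbols, the map $M\to M/\mathfrak mM$ is restriction to the annihilator of $\mathfrak m$. This annihilator consists of the expansions of the functions
$$
\gamma=\frac{x}{u-1}+\frac{\sigma x}{u+1}=\frac{2\,(ux_0+x_1)}{u^2-1},\qquad x\in\mathfrak g .
$$
The Laurent coefficients of $P_i(\gamma)$ at $u=1$ span the same space as the coefficients of $P_i(x_0+zx_1)$. $\square$

**Theorem 3.4.** *For every involution $\sigma$ the algebraic closure of $F_\sigma$ in $\mathrm S(\mathfrak g)$ has a lift. Its image is the centralizer of $\mathcal A_\sigma$ in $\mathrm U(\mathfrak g)^{\mathfrak g_0}$, and is maximal commutative there. In particular, $F_\sigma$ is the graded image of a commutative subalgebra of $\mathrm U(\mathfrak g)$.*

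Both theorems are proved in the next section.

## 4. Proof of Theorems 3.2 and 3.4

By Propositions 3.1 and 3.3 the algebras $F_\mu$ and $F_\sigma$ are Poisson commutative, and consist of invariants of $\mathfrak g_\mu$ and $\mathfrak g_0$ respectively. In view of Theorem 1.2 it remains to show that the pairs $(F_\mu,\mathfrak g_\mu)$ and $(F_\sigma,\mathfrak g_0)$ are admissible. We need two lemmas.

Denote by $\omega$ the Kirillov–Kostant symplectic form on any adjoint orbit. Let $y$ be a map from a complex manifold to an orbit. Locally $y=\operatorname{Ad}(a)\,y^\circ$ with $y^\circ$ constant, and for a suitable choice of the sign of $\omega$ we have $y^*\omega=d\,(y,da\,a^{-1})$. It follows that for any map $g$ from the manifold to $G$,
$$
y^*\omega=d\,(y,dg\,g^{-1})+(\operatorname{Ad}(g^{-1})\,y)^*\omega .
\tag{4.1}
$$

**Lemma 4.1.** *Let $Z$ be a smooth irreducible variety. Let $y_0,y_1:Z\to\mathfrak g$ be morphisms such that $\chi(y_0+sy_1)$ is constant on $Z\times\mathbb C$. Suppose that each of $y_0$, $y_1$ and $y_0+y_1$ takes values in a single orbit. Then*
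$$
(y_0+y_1)^*\omega=y_0^*\omega+y_1^*\omega .
$$

*Proof.* On a dense open subset of $Z\times\mathbb C$ the map $y=y_0+sy_1$ takes values in the orbit of a single element. Let $c+e$ be the Jordan decomposition of this element, with $c$ semisimple.

The centralizer $G_c$ is a Levi factor of some parabolic subgroup. Multiply the unipotent radical of that subgroup by the Jacobson–Morozov parabolic subgroup of $e$ in $G_c$. We get a parabolic subgroup $Q\subset G$ containing the centralizer of $c+e$. The element $e$ lies in the nilradical $\mathfrak u$ of the Lie algebra $\mathfrak p$ of $Q$, and $c$ is central in a Levi factor of $\mathfrak p$. In particular, the set $c+\mathfrak u$ is stable under $Q$.

The equivariant map from the orbit of $c+e$ to $G/Q$ gives a rational map from $Z\times\mathbb P^1$ to $G/Q$. Its indeterminacy locus has codimension at least 2, so it does not dominate $Z$. We may shrink $Z$ and assume that this map is a morphism. Lift it locally to a map $g$ with values in $G$. By continuity,
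$$
\operatorname{Ad}(g^{-1})\,y\in c+\mathfrak u\ \text{ for }s\ne\infty,\qquad \operatorname{Ad}(g^{-1})\,y_1\in\mathfrak u\ \text{ for }s=\infty .
\tag{4.2}
$$

Let $d$ be the differential along $Z$, and put $\Omega_s=d\,(y,dg\,g^{-1})$. Replace $g$ by $gp$, where $p$ takes values in $Q$. By (4.2) the form $(y,dg\,g^{-1})$ changes by $(c,dp\,p^{-1})$. The latter form is closed, since $(c,[\mathfrak p,\mathfrak p])=0$. So $\Omega_s$ is a well defined 2-form on $Z$ which depends regularly on $s\in\mathbb C$. Moreover, $\Omega_s/s$ is regular at $s=\infty$, with the value $\Omega_\infty=d\,(y_1,dg\,g^{-1})$. Therefore
$$
\Omega_s=\Omega_0+s\,\Omega_\infty .
\tag{4.3}
$$

Let $\mathfrak b\subset\mathfrak p$ be a Borel subalgebra containing $c$, with the nilradical $\mathfrak n\supset\mathfrak u$. The intersection of any orbit with a coset of $\mathfrak n$ in $\mathfrak b$ is isotropic, and so are all its subvarieties [CG, Theorem 3.3.7 and Proposition 1.3.30]. By (4.2) the last term of (4.1) then vanishes for each of our three maps. Thus $\Omega_0=y_0^*\omega$, $\Omega_1=(y_0+y_1)^*\omega$ and $\Omega_\infty=y_1^*\omega$. It remains to set $s=1$ in (4.3). $\square$

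The second lemma is the linear algebra behind the completeness criterion of [Bol].

**Lemma 4.2.** *Let $\alpha$ and $\beta$ be skew-symmetric forms on a finite-dimensional space. Suppose that $\ker(\alpha+t\beta)$ has dimension $r$ for every $t\in\mathbb C$. Let $L$ be the sum of these kernels over any infinite set of values of $t$. Let $K$ be the kernel of the restriction of $\alpha$ to $\ker\beta$. Then*
$$
\dim L\leqslant r+\tfrac12\operatorname{rank}\beta,\qquad \dim K\geqslant r .
$$
*If one of these inequalities is an equality, so is the other. In that case $K\subset L$, and the $\alpha$-orthogonal complement of $L+\ker\beta$ is $L$.*

*Proof.* By the Jordan–Kronecker theorem [Th] the space is a direct sum, orthogonal for both forms, of $r$ Kronecker blocks and of several Jordan blocks.

On a Kronecker block of dimension $2k+1$ the form $\beta$ has rank $2k$. This block contributes to $L$ a subspace of dimension $k+1$. Within the block, that subspace contains the kernel of $\beta$ and is its own $\alpha$-orthogonal complement.

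By our assumption, on a Jordan block of dimension $2m$ the form $\alpha$ is non-degenerate and $\alpha^{-1}\beta$ is nilpotent, with two Jordan cells of size $m$. Such a block contributes nothing to $L$, and $\beta$ has rank $2m-2$ on it. On the two-dimensional kernel of $\beta$ the form $\alpha$ is non-degenerate if $m=1$, and zero otherwise.

Both inequalities follow. Each is an equality exactly when $m=1$ for all Jordan blocks. In that case $L+\ker\beta$ is the direct sum of $L$ and the Jordan blocks, which gives the last statement. $\square$

**Proposition 4.3.** *The pair $(F_\mu,\mathfrak g_\mu)$ is admissible, and $F_\mu$ has transcendence degree $N=r+\frac12\dim G\mu$.*

*Proof.* Outside a closed subset of codimension at least 2, the whole line $x+\mathbb C\mu$ consists of regular elements. For such $x$ we can apply Lemma 4.2 to $\alpha=\alpha_x$ and $\beta=\alpha_\mu$. Here $L=L_x$ and $\ker\beta=\mathfrak g_\mu$. So the transcendence degree of $F_\mu$ is at most $N$.

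The null cone $\mathcal N$ of $F_\mu$ consists of those $x$ for which $\chi(\mu+sx)=\chi(\mu)$ for all $s$. The pairs
$$
(y_0,y_1)=(\operatorname{Ad}(g)\,\mu,\ \operatorname{Ad}(g)\,x),\qquad g\in G,\quad x\in\mathcal N,
$$
form a variety of dimension $\dim G\mu+\dim\mathcal N$. On it $y_1$ is nilpotent, and $y_0+y_1$ stays in one fibre of $\chi$. So this variety has a smooth irreducible locally closed subset $Z$ of the same dimension which satisfies the hypotheses of Lemma 4.1.

The map $(y_0,y_1,y_0+y_1)$ embeds $Z$ into a product of three orbits. By Lemma 4.1 the image is isotropic for the symplectic form $\omega\oplus\omega\oplus(-\omega)$. Hence
$$
\dim G\mu+\dim\mathcal N\leqslant\tfrac12\dim G\mu+\dim\mathfrak g-r .
$$
So $\mathcal N$ has codimension at least $N$. But $\mathcal N$ is a non-empty fibre of the map $\mathfrak g\to\operatorname{Spec}F_\mu$, so its codimension does not exceed the transcendence degree of $F_\mu$. Both numbers therefore equal $N$, and (A1) holds.

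For generic $x$ we are now in the equality case of Lemma 4.2. This gives (A3), and shows that the restriction of $\alpha_x$ to $\mathfrak g_\mu$ has generic rank $\dim\mathfrak g_\mu-r$. The latter is the known statement that $\mathfrak g_\mu$ has index $r$; see [CM]. Let $h\in\mathrm S(\mathfrak g_\mu)$ be a non-zero minor of that size in the matrix of the restricted form, with $h=1$ if the size is zero. If $h(x)\ne0$ and the line $x+\mathbb C\mu$ is regular, then $\dim K=r$ and hence $\dim L_x=N$. This is (A2). $\square$

**Proposition 4.4.** *Let $r_0$ be the rank of $\mathfrak g_0$. The pair $(F_\sigma,\mathfrak g_0)$ is admissible, and $F_\sigma$ has transcendence degree $N=\frac12(\dim\mathfrak g_1+r+r_0)$.*

*Proof.* As in [PY], consider the form $\beta_x(\xi,\eta)=(x_0,[\xi_1,\eta_1])$. For $s\ne0$ we have
$$
\bigl(\alpha_x+(s^2-1)\beta_x\bigr)(\xi,\eta)=\alpha_{x_0+x_1/s}\,(\xi_0+s\xi_1,\ \eta_0+s\eta_1).
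$$
If $x_0+x_1/s$ is regular, the kernel of this form has dimension $r$ and is spanned by the differentials of the functions $P_i(x_0+x_1/s)$. The remaining form $\alpha_x-\beta_x$ belongs to the semidirect product $\mathfrak g_0\ltimes\mathfrak g_1$ with abelian ideal $\mathfrak g_1$. By [P] its kernel has dimension $r$ outside a closed subset of codimension at least 2. So Lemma 4.2 applies to $\alpha_x$ and $\beta_x$ outside such a subset, with $L=L_x$.

Let $h\in\mathrm S(\mathfrak g_0)$ be the discriminant of $\mathfrak g$ evaluated at $x_0$. It is non-zero because $\mathfrak g_0$ contains regular semisimple elements of $\mathfrak g$. Suppose that $h(x)\ne0$. The centralizer of $x_0$ is then a Cartan subalgebra $\mathfrak h_0\oplus\mathfrak h_1$, where $\mathfrak h_i\subset\mathfrak g_i$ and $\dim\mathfrak h_0=r_0$. We have $\ker\beta_x=\mathfrak g_0\oplus\mathfrak h_1$, so that $r+\frac12\operatorname{rank}\beta_x=N$.

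Already on $\mathfrak g_0$ the form $\alpha_x$ has rank $\dim\mathfrak g_0-r_0=\dim\ker\beta_x-r$. Hence $\dim K=r$ and $\dim L_x=N$. This gives the transcendence degree and (A2). Since $K\cap\mathfrak g_0\subset\mathfrak h_0$, counting dimensions gives $K+\mathfrak g_0=\ker\beta_x$. Therefore $L_x+\mathfrak g_0=L_x+\ker\beta_x$, and (A3) follows from Lemma 4.2.

On the null cone of $F_\sigma$ the elements $x_1$ and $x_0+sx_1$ are nilpotent. Choose in it a smooth irreducible locally closed subset $Z$ of maximal dimension, on which $x$ and $x_1$ stay in single $G$-orbits and $x_0$ stays in a single adjoint orbit of $\mathfrak g_0$. Lemma 4.1 gives $x^*\omega=x_0^*\omega+x_1^*\omega$. The map $-\sigma$ fixes $x_1$ and changes the sign of $\omega$, so $x_1^*\omega=0$. The restriction of $\omega$ to the adjoint orbit of $\mathfrak g_0$ is the symplectic form of that orbit. Thus $(x,x_0)$ embeds $Z$ into a product of two orbits as a subvariety isotropic for $\omega\oplus(-\omega)$, and
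$$
\dim Z\leqslant\tfrac12(\dim\mathfrak g-r)+\tfrac12(\dim\mathfrak g_0-r_0)=\dim\mathfrak g-N .
$$
The opposite inequality is automatic, so (A1) holds. $\square$

Theorems 3.2 and 3.4 now follow from Theorem 1.2 and the remarks after it.
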